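\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[a4paper,left=2.5cm,right=2.5cm,top=3cm,bottom=3cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator*{\essinf}{ess\,inf}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\eE}{\mathcal E}
\newcommand{\fF}{\mathcal F}
\newcommand{\aA}{\mathcal A}
\newcommand{\dD}{\mathcal D}
\newcommand{\1}{\mathbf 1}
\newcommand{\rd}{\mathrm d}
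\newcommand{\eps}{\varepsilon}
\newcommand{\RCD}{\mathrm{RCD}}

\begin{document}

\title[Schilder's theorem for reversible diffusions]{Two times are enough: Schilder's theorem for arbitrary reversible diffusions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the small-time large-deviation principle for the paths of an arbitrary reversible diffusion, from quasi-every starting point. The rate function is the kinetic energy for a point metric which is recovered from the heat flow, on a suitable compact model of the state space. No heat kernel, Harnack inequality, curvature bound or local compactness is needed. On proper metric spaces Schilder's theorem turns out to be equivalent to an integrated Varadhan formula. As applications we answer a question of Gigli, Tamanini and Trevisan on non-proper $\RCD$ spaces and treat sticky-reflecting Brownian motion in all bounded smooth domains.
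\end{abstract}
\maketitle

\section{Introduction}

A remarkable theorem of Hino and Ram\'irez \cite{HR} says that every reversible diffusion $X$ is Gaussian in small time: the stationary process passes from a set $A$ to a set $B$ in time $t$ with probability $\exp(-(d(A,B)^2+o(1))/4t)$, for a set distance determined by the Dirichlet form. It is natural to ask whether Schilder's theorem \cite{Sch} is equally universal, that is, whether
\begin{equation}\label{eq:informal}
\PP_x\big((X_{\eps t})_{t\geq 0}\approx\omega\big)\asymp\exp\Big(-\frac1{4\eps}\int_0^\infty|\dot\omega_t|^2\,\rd t\Big),\qquad \eps\to0,
\end{equation}
for paths $\omega$ issued from a given point $x$. Upper bounds of this type are known in considerable generality. The known lower bounds rely on further structure, such as a stochastic differential equation, an explicit kernel, a Harnack inequality or a curvature bound. In this note we show that reversibility alone suffices.

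\smallskip

Our starting point is an idea of Bormann, Monsaingeon, Renger and von Renesse \cite{BMRR}. They observed that the heat flow pins down a point metric through the Hino--Ram\'irez distances of open sets, and used this to rule out a Wasserstein gradient flow structure for Wentzell boundary conditions. We use the same recovery constructively. Iterating it produces, for every reversible diffusion, a compact model of the state space with a possibly infinite metric, which can be chosen to carry any countable family of bounded intrinsically Lipschitz observables (Proposition~\ref{prop:model}). Our main result, Theorem~\ref{thm:main}, states that \eqref{eq:informal} holds in every such model for all $x$ outside a set of capacity zero. The exceptional set cannot be avoided, but it contains no point at which the transition density grows at most polynomially as $t\to0$.

\smallskip

When the state space comes with a proper metric, we deduce that \eqref{eq:informal} holds for this metric, and the metric is geodesic, if and only if Varadhan's formula holds between Borel sets and open sets (Theorem~\ref{thm:iff}). In this sense two times are enough. Without properness we obtain a weak large-deviation principle, which settles a question raised in \cite{GTT}. The main new ingredient is analytic. Products of resolvents, evaluated at quasi-every point, belong to a Hardy space in the square root of the spectral parameter. This forces their exponential decay rates to exist pointwise, and takes over the usual role of the Harnack inequality.

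\section{Our Setting: reversible diffusions and their set distance}

Let $E$ be a Polish space with a Borel probability measure $\mu$. Let $(\eE,\fF)$ be a symmetric, quasi-regular, strongly local Dirichlet form on $L^2(\mu)$ with $1\in\fF$ and $\eE(1)=0$. We write $L$ for its generator, $P_t=e^{tL}$, $\eE_1=\eE+\|\cdot\|_2^2$, and $(X_t,\PP_x)$ for an associated conservative diffusion with Borel transition function. Infinite measures are treated in Section~\ref{ssec:RCD}. The energy measure is normalised by
\[
\int\psi\,\rd\Gamma(f)=\eE(f,f\psi)-\tfrac12\eE(f^2,\psi),\qquad f,\psi\in\fF\cap L^\infty,
\]
so that $\Gamma(f)=|\nabla f|^2\mu$ when $L=\Delta$. The class
\[
\dD_0:=\{f\in\fF\cap L^\infty:\ \Gamma(f)\leq\mu\}
\]
is stable under change of sign, addition of constants, finite minima and bounded a.e.\ limits.

We use the standard potential theory of \cite{FOT,CF}. ``Quasi-everywhere'' (q.e.) means outside a set of capacity zero, or equivalently outside a set which is $\PP_\mu$-a.s.\ never hit. Elements of $\fF$ are taken quasi-continuous. An a.e.\ inequality $f\leq g$ between quasi-continuous functions holds q.e., a sequence converging in $\fF$ has a q.e.\ convergent subsequence, and $\mathrm{Cap}(|f|>\lambda)\leq\eE_1(f)/\lambda^2$. A quasi-continuous function is $\PP_x$-a.s.\ continuous along $X$ for q.e.\ $x$. For bounded Borel $h$ and $z>0$,
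\[
R_zh(x):=z^2\int_0^\infty e^{-z^2t}\,\EE_xh(X_t)\,\rd t
\]
is a quasi-continuous version of $z^2(z^2-L)^{-1}h$. In our normalisation the results of Hino and Ram\'irez read as follows.

\begin{theorem}[{\cite[Theorems 1.1--1.3]{HR}}]\label{thm:HR}
Let $\mu(A)>0$. There is an a.e.\ largest function $d_A:E\to[0,\infty]$ which vanishes a.e.\ on $A$ and satisfies $d_A\wedge k\in\dD_0$ for all $k>0$. If $\mu(B)>0$, then
\[
\lim_{t\to0}4t\log\int_BP_t\1_A\,\rd\mu=-\essinf_Bd_A^2 .
\]
Moreover $(-4t\log P_t\1_A)\wedge k\to d_A^2\wedge k$ in measure, for every $k>0$.
\end{theorem}

We set $d_A=\infty$ if $\mu(A)=0$. In all cases
\begin{equation}\label{eq:max}
f\in\dD_0,\quad f\leq0\text{ a.e.\ on }A\qquad\Longrightarrow\qquad f\leq d_A\text{ a.e.}
\end{equation}
Large-deviation principles (LDPs) have speed $1/\eps$ and are understood as in \cite{DZ}. A \emph{weak} LDP requires the upper bound only for compact sets.

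Small-time LDPs for elliptic diffusions go back to Varadhan \cite{Var}, and his heat kernel formula was extended to measurable coefficients by Norris \cite{Nor}. Theorem~\ref{thm:HR} builds on \cite{Ram} and was extended to infinite measures in \cite{AH}. On path space, Jarecki proved upper bounds for local Dirichlet forms \cite{Jar1} and the full LDP in Harnack-type Dirichlet spaces \cite{Jar2}; see also \cite{FV} for uniformly subelliptic operators. Particular infinite-dimensional diffusions were treated in \cite{Zha,RZ}. Gigli, Tamanini and Trevisan \cite{GTT} proved the LDP for heat kernels and paths on proper $\RCD(\kappa,\infty)$ spaces, and asked whether the heat kernel LDP survives in the weak sense without properness. Casteras, Monsaingeon and Nenna \cite{CMN} obtained Schilder's theorem for sticky-reflecting Brownian motion in a half-space from an explicit kernel, leaving general domains open.

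\section{Recovering a point metric from the heat flow}

\subsection{Varadhan models}
The functions $d_A$ need not come from a metric on $E$. We therefore allow a change of state space.

\begin{definition}\label{def:model}
A \emph{Varadhan model} $(K,d,\Phi)$ consists of a compact metrizable space $K$, a function $d:K\times K\to[0,\infty]$ and a quasi-continuous Borel map $\Phi:E\to K$ such that
\begin{enumerate}
\item[(M1)] $d(\xi,\zeta)=\sup_j|f_j(\xi)-f_j(\zeta)|$ for a sequence $f_j\in C(K)$ which separates points and satisfies $f_j\circ\Phi\in\dD_0$;
\item[(M2)] for every open $U\subset K$ the function $d(\cdot,U)$ is upper semicontinuous, and $d_{\Phi^{-1}U}=d(\Phi(\cdot),U)$ a.e.
\end{enumerate}
\end{definition}

\begin{remark}
Topological notions refer to the topology of $K$. It is induced by the metric $\rho(\xi,\zeta)=\sum_{j\geq1}2^{-j}(|f_j(\xi)-f_j(\zeta)|\wedge1)\leq d(\xi,\zeta)$. Condition (M2) is a variant of the compatibility of set distances imposed in \cite[Section 4.3]{BMRR}. Related realisations of Dirichlet forms and measurable metrics by extended metrics appear in \cite{Wea,AES}.
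\end{remark}

\begin{proposition}\label{prop:model}
For every countable $\aA_0\subset\dD_0$ there is a Varadhan model in which each $f\in\aA_0$ equals $\hat f\circ\Phi$ q.e.\ for some $\hat f\in C(K)$.
\end{proposition}

\begin{proof}
Let $\aA\subset\dD_0$ be the smallest set containing $\aA_0\cup\{0\}$ and stable under
\[
f\mapsto-f,\qquad f\mapsto f+q,\qquad(f,g)\mapsto f\wedge g,\qquad f\mapsto d_{\{f>0\}}\wedge k,
\]
for $q\in\Q$ and $k\in\N$. It is countable. Choose bounded quasi-continuous Borel versions, put $\Phi=(f)_{f\in\aA}:E\to\R^\aA$, and let $K$ be the support of $\Phi_\#\mu$, which is compact. The quasi-continuous function $\dist(\Phi,K)$ vanishes a.e., hence q.e., so we may modify $\Phi$ on a set of capacity zero to take values in $K$. Let $\hat f$ denote the coordinates on $K$ and set $d(\xi,\zeta)=\sup_{f\in\aA}|\hat f(\xi)-\hat f(\zeta)|$. Then (M1) holds.

A non-strict inequality between continuous functions which holds $\Phi_\#\mu$-a.e.\ holds on all of $K$. Hence $f\mapsto\hat f$ respects the first three operations, and the sets $\{\hat f>0\}$ form a base of the topology. Let $V=\{\hat f>0\}$ be nonempty and $g=d_{\{f>0\}}\wedge k$. We claim that
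\begin{equation}\label{eq:claim}
\hat g=d(\cdot,\overline V)\wedge k\qquad\text{on }K.
\end{equation}
Since $gf^+=0$ a.e., $\hat g$ vanishes on $\overline V$, which gives ``$\leq$''. Conversely let $0<r<d(\xi,\overline V)\wedge k$. For each $\zeta\in\overline V$ there is $h\in\aA$ with $\hat h(\zeta)<0$ and $\hat h(\xi)>r$. By compactness, a finite minimum $h$ of such functions satisfies $\hat h<0$ on $\overline V$ and $\hat h(\xi)>r$. By \eqref{eq:max} we have $h\wedge k\leq g$ a.e., so $\hat g(\xi)\geq r$. This proves \eqref{eq:claim}.

A nonempty open set $U$ is a countable union of such sets $V_l$ with $\overline V_l\subset U$. Thus $d(\cdot,U)\wedge k=\inf_l\hat g_l$, which is upper semicontinuous. The function $\inf_lg_l$ lies in $\dD_0$ and vanishes a.e.\ on $\Phi^{-1}U$, so it is at most $d_{\Phi^{-1}U}\wedge k$. The reverse inequality holds because $d_{\Phi^{-1}U}\leq d_{\Phi^{-1}V_l}$. Since $k$ is arbitrary, (M2) follows.
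\end{proof}

\subsection{State spaces with a given metric}
Suppose now that $\mu$ has full support and that $d$ is a metric inducing the topology of $E$. We say that \emph{Varadhan's formula holds for $d$} if
\begin{equation}\label{eq:V}
\lim_{t\to0}4t\log\PP_\mu(X_0\in B,\ X_t\in U)=-\essinf_Bd(\cdot,U)^2\tag{V}
\end{equation}
for all Borel sets $B$ of positive measure and all nonempty open sets $U$. By Theorem~\ref{thm:HR} this is equivalent to $d_U=d(\cdot,U)$ a.e.\ for all such $U$. It holds in particular if $\dD_0$ is the class of bounded $1$-Lipschitz functions. Recall that $(E,d)$ is \emph{proper} if its closed balls are compact.

\begin{proposition}\label{prop:embed}
Under \eqref{eq:V} there is a Varadhan model $(K,d_K,\Phi)$ in which $\Phi$ is both a topological and an isometric embedding. If $(E,d)$ is proper, every point of $K\setminus\Phi(E)$ has infinite distance from $\Phi(E)$.
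\end{proposition}

\begin{proof}
Let $(x_j)$ be dense in $E$. The functions $d(x_j,\cdot)\wedge k$, $k\in\N$, lie in $\dD_0$, being uniform limits of $d(\cdot,B(x_j,r))\wedge k$ as $r\to0$. Take them as $\aA_0$ in the preceding construction. By \eqref{eq:V} and induction, every $f\in\aA$ has a $1$-Lipschitz version, and we use these versions. Then $\Phi$ is continuous, and $\Phi(E)$ is a dense subset of $K$ because $\mu$ has full support. The family $\aA_0$ generates both the topology and the metric of $E$, which gives the first claim. If $\xi=\lim\Phi(y_l)$ and $d_K(\Phi(x_1),\xi)<k$, then $d(x_1,y_l)<k$ for large $l$. In a proper space a subsequence of $(y_l)$ converges, so $\xi\in\Phi(E)$.
\end{proof}

\section{Schilder's Theorem from quasi-every Starting Point}

Fix a Varadhan model and set $Y_t=\Phi(X_t)$ and $Y^\eps_t=Y_{\eps t}$. On $\Omega=C([0,\infty);K)$, with the topology of locally uniform convergence, define
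\[
J(\omega):=\sup_{0\leq t_0<\dots<t_n}\sum_{i=1}^n\frac{d(\omega_{t_{i-1}},\omega_{t_i})^2}{4(t_i-t_{i-1})}=\frac14\int_0^\infty|\dot\omega_t|^2\,\rd t .
\]
Here $|\dot\omega|$ is the metric speed for $d$, and the integral is $+\infty$ unless $\omega$ is locally absolutely continuous for $d$. Let $J_\xi(\omega)=J(\omega)$ if $\omega_0=\xi$, and $J_\xi(\omega)=\infty$ otherwise. By (M1), $J$ is lower semicontinuous. Its sublevel sets are compact since
\begin{equation}\label{eq:holder}
\rho(\omega_s,\omega_t)\leq d(\omega_s,\omega_t)\leq2\sqrt{J(\omega)|t-s|}.
\end{equation}

\begin{definition}
A point $x\in E$ is \emph{tame} if $Y$ is $\PP_x$-a.s.\ continuous and there are $C,N>0$ such that $\PP_x(X_t\in\cdot)\leq Ct^{-N}\mu$ for $0<t\leq1$.
\end{definition}

\subsection{Heuristics via exponential clocks}
To make the process follow a path, one would like to lead it through small sets $U_1,\dots,U_n$. Theorem~\ref{thm:HR} cannot simply be iterated for this purpose, since the likely points of arrival in $U_i$ might differ from the good points of departure. Nor does it concern an individual starting point. We therefore inspect the process at independent exponential times of rates $c_i^2z^2$, where $z=1/\eps$. The probability of finding it in the successive sets is a product of resolvents, hence holomorphic in $z$. A step of length $\ell$ in time $\eps\theta$ should cost $\ell^2/4\theta+c_i^2\theta$. This is minimal at $\theta=\ell/2c_i$, so the constants $c_i$ can be tuned to enforce any prescribed timetable. We now make this rigorous.

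\subsection{The upper bound}
The stationary estimate follows the usual route through forward and backward martingales; compare \cite{Jar1,RZ}.

\begin{lemma}\label{lem:stat}
For $g\in\dD_0$ and $t,\eta>0$,
\begin{equation}\label{eq:osc}
\PP_\mu\Big(\osc_{[0,t]}g(X)>\eta\Big)\leq4e^{-\eta^2/16t}.
\end{equation}
Moreover $\limsup_{\eps\to0}\eps\log\PP_\mu(Y^\eps\in F)\leq-\inf_FJ$ for all closed $F\subset\Omega$.
\end{lemma}

\begin{proof}
By the Lyons--Zheng decomposition \cite[Theorem 5.7.1]{FOT}, for $0\leq r\leq s\leq t$,
\[
g(X_s)-g(X_r)=\tfrac12(M_s-M_r)+\tfrac12(\widehat M_{t-s}-\widehat M_{t-r})\qquad\PP_\mu\text{-a.s.}
\]
Here $M,\widehat M$ are continuous martingales starting at $0$, for the forward and backward filtrations respectively, whose quadratic variations grow at rate at most $2$. The exponential martingale inequality gives \eqref{eq:osc}. Separating the two martingale parts by Cauchy--Schwarz we also obtain
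\begin{equation}\label{eq:mgf}
\EE_\mu e^{\ell(Y^\eps)/\eps}\leq\exp\Big(\frac1\eps\sum_i\lambda_i^2\Delta_i\Big),\qquad\ell(\omega):=\sum_i\lambda_i\big(f_{j_i}(\omega_{t_i})-f_{j_i}(\omega_{t_{i-1}})\big),
\end{equation}
for all $t_0<\dots<t_n$, indices $j_i$ and real $\lambda_i$, where $\Delta_i=t_i-t_{i-1}$.

Let $r<J(\omega)$. Choose the $t_i,j_i$ such that $a_i=f_{j_i}(\omega_{t_i})-f_{j_i}(\omega_{t_{i-1}})$ satisfy $\sum a_i^2/4\Delta_i>r$, and put $\lambda_i=a_i/2\Delta_i$. Then $\{\ell>r+\sum\lambda_i^2\Delta_i\}$ is an open neighbourhood of $\omega$, of probability at most $e^{-r/\eps}$ by \eqref{eq:mgf}. This gives the upper bound for compact sets. Finally, for $b>0$ the set of $\omega$ with
\[
\osc_{[(l-1)2^{-k},\,l2^{-k}]}f_j(\omega)\leq4\sqrt{2^{-k}(b+j+k+2\log l)}\qquad\text{for all }j,k,l\geq1
\]
is compact. By \eqref{eq:osc}, $Y^\eps$ lies outside it with probability at most $Ce^{-b/\eps}$ for $\eps\leq1$. The laws are thus exponentially tight, and the bound extends to closed sets.
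\end{proof}

\begin{proposition}\label{prop:upper}
For q.e.\ $x$, and for every tame $x$,
\[
\limsup_{\eps\to0}\eps\log\PP_x(Y^\eps\in F)\leq-\inf_FJ_{\Phi(x)}\qquad\text{for all closed }F\subset\Omega.
\]
\end{proposition}

\begin{proof}
It suffices to prove the bound with $J$, since $F$ may be intersected with $\{\omega_0=\Phi(x)\}$. Outside a Borel set of capacity zero, which we discard, the law of $Y$ under $\PP_x$ is a Borel kernel on $\Omega$.

Fix a closed set $F$ and $r<\inf_FJ$. Let $F'$ be the set of $\omega$ such that $\omega(a+b\,\cdot)\in F$ for some $a\in[0,1]$ and $b\in[\frac12,1]$. It is closed, and $\inf_{F'}J\geq\inf_FJ$. Let $H_n$ be the event that $Y^\eps\in F$ for some $\eps\in[\frac1{2n},\frac1n]$, and let $B_n=\{x:\PP_x(H_n)>e^{-rn}\}$. If $H_n$ occurs for the path shifted by a time in $[\frac ln,\frac{l+1}n]$, then $Y^{1/n}_{l+\cdot}\in F'$. So for compact $C\subset B_n$, the strong Markov property at the hitting time $T_C$ and stationarity give
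\[
e^{-rn}\,\PP_\mu(T_C<1)\leq n\,\PP_\mu(Y^{1/n}\in F').
\]
Hitting times of Borel sets are approximated by those of compact subsets, so the same holds for $T_{B_n}$. By Lemma~\ref{lem:stat}, $\sum_n\PP_\mu(T_{B_n}<1)<\infty$. Hence $\limsup_nB_n$ is $\PP_\mu$-a.s.\ not hit before time $1$, and by stationarity it has capacity zero. Outside this set $\limsup\eps\log\PP_x(Y^\eps\in F)\leq-r$.

Apply this to the countably many sets $F_{s,k}=\{\dist(\cdot,\{J\leq s\})\geq1/k\}$, with $k\in\N$ and rational $0<r<s$. A closed set on which $J>s$ lies in some $F_{s,k}$, because $\{J\leq s\}$ is compact. This proves the q.e.\ statement.

Now let $x$ be tame. The law of $Z^\eps=Y_{\eps^2+\eps\,\cdot}$ under $\PP_x$ is at most $C\eps^{-2N}$ times that of $Y^\eps$ under $\PP_\mu$, so $Z^\eps$ satisfies the upper bound. As $J$ has compact sublevels, it remains to show that $Z^\eps$ and $Y^\eps$ are exponentially equivalent. For $t\leq1$ and $s\geq t$, \eqref{eq:osc} yields
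\[
\PP_x\Big(\osc_{[s,s+t]}f_j(Y)>\eta\Big)\leq4Ct^{-N}e^{-\eta^2/16t}.
\]
Using this on the intervals $[2^{-k}t,2^{1-k}t]$ with thresholds $\eta/2k^2$, and continuity at time $0$, we get
\[
\PP_x\Big(\osc_{[0,t]}f_j(Y)>\eta\Big)\leq\sum_{k\geq1}4C\Big(\frac{2^k}t\Big)^N\exp\Big(-\frac{2^k\eta^2}{64k^4t}\Big)\leq e^{-c/t}
\]
for some $c>0$ and all small $t$. With $t=\eps^2$, a union bound over $O(T/\eps)$ intervals gives $\eps\log\PP_x(\sup_{[0,T]}|f_j(Z^\eps)-f_j(Y^\eps)|>2\eta)\to-\infty$ for all $j,T,\eta$, as required.
\end{proof}

\subsection{Hardy spaces and the existence of decay rates}
Complex analysis is an established source of Gaussian upper bounds \cite{CS}; we use it for lower bounds. The following lemma is an elementary case of the Ahlfors--Heins theorem \cite{AhH}. We write $H^2$ for the Hardy space of the unit disc.

\begin{lemma}\label{lem:scalar}
Let $f\in H^2$, and suppose that $\varphi(z)=f(1-2/z)$ is nonnegative and nonincreasing for real $z\geq2$. Then $\tau=-\lim_{z\to\infty}z^{-1}\log\varphi(z)$ exists in $[0,\infty]$, and
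\[
\varphi(z)\leq\|f\|_{H^2}\sqrt z\,e^{-\tau(z-1)},\qquad z\geq2.
\]
\end{lemma}

\begin{proof}
Assume $f\not\equiv0$. Put $w=1-2/z$ and $r=z-1=\frac{1+w}{1-w}$. The canonical factorisation \cite[Chapter 2]{Dur} gives $f=e^{-\tau r}Bg$, where $\tau\geq0$ is the mass of the singular measure at $1$, $B$ is a Blaschke product, $\|Bg\|_{H^2}=\|f\|_{H^2}$, and $\log|g|$ is the Poisson integral of a finite signed measure with no atom at $1$. The stated bound holds for this $\tau$, because $|Bg(w)|\leq\|f\|_{H^2}(1-w^2)^{-1/2}$. By dominated convergence, $\log|g(w)|=o(r)$ as $w\uparrow1$.

Let $a_j$ be the zeros of $B$ in the half-plane $\Re r>0$. Then $\sum_j\Re a_j/(1+|a_j|^2)<\infty$, and for real $r$
\[
-\log|B|=\sum_jG(r,a_j),\qquad G(r,a)=\frac12\log\Big(1+\frac{4r\Re a}{|r-a|^2}\Big).
\]
There is an absolute constant $C$ such that
\[
\frac1{R^2}\int_R^{2R}G(r,a)\,\rd r\leq\frac{C\Re a}{R^2+|a|^2}.
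\]
Indeed, if $\dist(a,[R,2R])\geq R/2$, then $|r-a|^2\geq c(R^2+|a|^2)$ and we use $\log(1+s)\leq s$. Otherwise $R/2\leq\Re a\leq|a|\leq3R$, and the integral is at most $\int_\R\log(1+24R^2/s^2)\,\rd s=C'R$. Summing over $j$, dominated convergence gives $R^{-2}\int_R^{2R}\big|\log|B|\big|\,\rd r\to0$ as $R\to\infty$.

Consequently the functions $s\mapsto-R^{-1}\log\varphi(1+Rs)$ converge to $\tau s$ in $L^1(1,2)$. They are monotone and their limit is continuous, so they converge at $s=3/2$. This is the claim.
\end{proof}

\begin{lemma}\label{lem:vector}
Let $\varphi_z(x)\geq0$, $z\geq2$, be Borel in $x$, and continuous and nonincreasing in $z$. Suppose that $z\mapsto\varphi_z$ extends to a bounded holomorphic map from $\{\Re z>1\}$ into the complexification of $L^2(\mu)$. Then $\tau(x)=-\lim_{z\to\infty}z^{-1}\log\varphi_z(x)$ exists a.e., and
\begin{equation}\label{eq:majorant}
\varphi_z\leq W\sqrt z\,e^{-\tau(z-1)}\quad\text{a.e., for some }W\in L^2(\mu).
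\end{equation}
If the extension is bounded and holomorphic into the complexification of $\fF$, and each $\varphi_z$ is quasi-continuous, then the limit exists q.e.
\end{lemma}

\begin{proof}
The map $w=1-2/z$ sends the half-plane onto the unit disc. Expand $\varphi_z=\sum_ja_jw^j$. The coefficients are real, and $\sum\|a_j\|_2^2<\infty$ by Parseval's identity. Hence $W=(\sum a_j^2)^{1/2}\in L^2(\mu)$. For a.e.\ $x$, the function $\sum a_j(x)w^j$ has $H^2$-norm $W(x)<\infty$ and equals $\varphi_z(x)$ for all rational $z\geq2$, hence for all $z\geq2$. Lemma~\ref{lem:scalar} applies.

In the second case $\sum\eE_1(a_j)<\infty$, and we take the $a_j$ quasi-continuous. The function $W_k=(\sum_{j\leq k}a_j^2)^{1/2}$ satisfies $\eE_1(W_k)\leq\sum_j\eE_1(a_j)$, by the triangle inequality and the formula $\eE(u)=\sup_{t>0}\frac1{2t}\EE_\mu|u(X_t)-u(X_0)|^2$. Letting $k\to\infty$ we get $\mathrm{Cap}(W>\lambda)\leq C/\lambda^2$, so $W<\infty$ q.e. For rational $z$ the series converges in $\fF$, so its pointwise sum is $\varphi_z$ q.e. We conclude as before.
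\end{proof}

\subsection{Identification of the rates through the metric}
A \emph{chain} consists of open sets $U_1,\dots,U_n\subset K$ and numbers $c_1,\dots,c_n>0$. Starting from $h^{n+1}_z=1$ and $\Lambda_{n+1}=0$, define for $i=n,\dots,1$
\[
h^i_z:=R_{c_iz}\big(\1_{\Phi^{-1}U_i}\,h^{i+1}_z\big),\qquad\Lambda_i(\xi):=\inf_{\zeta\in U_i}\big\{c_id(\xi,\zeta)+\Lambda_{i+1}(\zeta)\big\}.
\]
With $V_{i,r}=U_i\cap\{\Lambda_{i+1}<r\}$ we have
\begin{equation}\label{eq:Lambda}
\Lambda_i=\inf_{r\in\Q,\,r>0}\big\{r+c_id(\cdot,V_{i,r})\big\}.
\end{equation}
By (M2) and induction, the sets $V_{i,r}$ are open and the functions $\Lambda_i$ are upper semicontinuous.

\begin{proposition}\label{prop:chain}
For every chain, the estimate
\begin{equation}\label{eq:chain}
\liminf_{z\to\infty}\frac1z\log\big(R_{c_1z}^kh^1_z\big)(x)\geq-\Lambda_1(\Phi(x))
\end{equation}
holds with $k=0$ for q.e.\ $x$. At a tame point it holds for every integer $k>N$.
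\end{proposition}

\begin{proof}
We first show that the rates exist. For $\Re z>0$ and real $\lambda$ we have $|z^2+\lambda^2|=|z+i\lambda||z-i\lambda|\geq\Re z\,(|z|^2+\lambda^2)^{1/2}$. By the spectral theorem,
\begin{equation}\label{eq:resolvent}
\|(z^2-L)^{-1}\|_{L^2\to L^2}\leq\frac1{|z|\Re z},\qquad\|(z^2-L)^{-1}\|_{L^2\to\fF}\leq\frac{\max(1,|z|^{-1})}{\Re z}.
\end{equation}
Thus $z^{-2(n-i+1)}h^i_z$ extends to a bounded holomorphic $\fF$-valued map on $\{\Re z>1\}$. For each $x$ it is the Laplace transform, in the variable $z^2$, of a positive measure. By Lemma~\ref{lem:vector},
\[
\tau_i(x):=-\lim_{z\to\infty}z^{-1}\log h^i_z(x)\quad\text{exists q.e.}
\]

Next we bound the gradient of $\tau_i$, by a resolvent version of the logarithmic transform used in \cite{Ram,HR}. Fix $i$ and $M>0$, and write
\[
h=\1_{\Phi^{-1}U_i}h^{i+1}_z,\qquad v=h^i_z+e^{-Mz},\qquad u_z=-z^{-1}\log v.
\]
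For $z\geq2$ the functions $u_z\in\fF$ are uniformly bounded, and they converge q.e.\ to $u=\tau_i\wedge M$. For bounded $\psi\in\fF$ with $\psi\geq0$, the resolvent equation and the chain rule give
\[
c_i^2z^2\int(h-h^i_z)\frac\psi v\,\rd\mu=\eE(v,\psi/v)=-z\,\eE(u_z,\psi)-z^2\int\psi\,\rd\Gamma(u_z).
\]
Since $h^i_z\leq v$, it follows that
\begin{equation}\label{eq:eikonal}
\int\psi\,\rd\Gamma(u_z)+c_i^2\int\psi\,\frac hv\,\rd\mu\leq c_i^2\int\psi\,\rd\mu-\frac1z\eE(u_z,\psi).
\end{equation}
Taking $\psi=1$ we get $\eE(u_z)\leq c_i^2$ and $\int h/v\,\rd\mu\leq1$. In particular $u_z\to u$ weakly in $\fF$. We draw three conclusions.
\begin{enumerate}[(i)]
\item The function $u$ is quasi-continuous. Indeed, by Mazur's lemma suitable convex combinations of the $u_z$, $z\geq l$, converge in $\fF$ as $l\to\infty$, and they converge to $u$ q.e.
\item We have $u/c_i\in\dD_0$. Indeed, $\int\psi\,\rd\Gamma(\cdot)$ is weakly lower semicontinuous on $\fF$, so \eqref{eq:eikonal} gives $\int\psi\,\rd\Gamma(u)\leq c_i^2\int\psi\,\rd\mu$ for all $\psi$ as above.
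\item We have $u\leq\tau_{i+1}$ a.e.\ on $\Phi^{-1}U_i$. Indeed, $h/v\to\infty$ a.e.\ on $\Phi^{-1}U_i\cap\{\tau_{i+1}<u\}$, so this set is null by Fatou's lemma.
\end{enumerate}

Assume inductively that $\tau_{i+1}\leq\Lambda_{i+1}\circ\Phi$ a.e., which is trivial for $i=n$. By (ii) and (iii), $(u-r)/c_i$ lies in $\dD_0$ and is nonpositive a.e.\ on $\Phi^{-1}V_{i,r}$. Hence $u\leq r+c_id(\Phi,V_{i,r})$ a.e., by \eqref{eq:max} and (M2). Using \eqref{eq:Lambda} and letting $M\to\infty$ we obtain $\tau_i\leq\Lambda_i\circ\Phi$ a.e. Finally, $\Lambda_1\wedge M$ is a decreasing limit of continuous functions on $K$. So (i) upgrades the inequality $\tau_1\leq\Lambda_1\circ\Phi$ from a.e.\ to q.e., which is the first claim.

Now let $x$ be tame with $\Lambda_1(\Phi(x))<\infty$, and let $k>N$. Choose jointly measurable densities $0\leq p_t\leq C(t\wedge1)^{-N}$ for the law of $X_t$ under $\PP_x$, and set
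\[
g_\alpha=\int_0^\infty\frac{t^{k-1}}{(k-1)!}e^{-\alpha t}p_t\,\rd t\in L^\infty(\mu),\qquad\alpha>0.
\]
Since $P_sp_t=p_{s+t}$, we have $(1-L)^{-k}g_\alpha=(\alpha-L)^{-k}g_1$, that is,
\[
g_\alpha=\big(I+(1-\alpha)(\alpha-L)^{-1}\big)^kg_1 .
\]
Put $\alpha=c_1^2z^2$. By \eqref{eq:resolvent} the first part of Lemma~\ref{lem:vector} applies to $z^{-k}g_\alpha$; call its decay rate $\sigma$. The kernel $R^k_{c_1z}(x,\cdot)$ has density $q_z=\alpha^kg_\alpha$. For $\eta>0$, the set $V=\{\Lambda_1<\Lambda_1(\Phi(x))+\eta\}$ is an open neighbourhood of $\Phi(x)$, so $\int_{\Phi^{-1}V}q_z\,\rd\mu\to1$ by path continuity. In view of \eqref{eq:majorant}, the set $B=\Phi^{-1}V\cap\{\sigma<\eta\}$ must have positive measure. Almost everywhere on $B$,
\[
e^{z(\Lambda_1(\Phi(x))+2\eta)}\,q_zh^1_z\to\infty .
\]
Integrating over $B$, using Fatou's lemma and letting $\eta\to0$ proves \eqref{eq:chain}.
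\end{proof}

\subsection{The large-deviation principle}

\begin{theorem}\label{thm:main}
Let $(K,d,\Phi)$ be any Varadhan model. For q.e.\ $x\in E$, and for every tame $x$, the laws of $(\Phi(X_{\eps t}))_{t\geq0}$ under $\PP_x$ satisfy the LDP on $C([0,\infty);K)$ with the good rate function $J_{\Phi(x)}$.
\end{theorem}

\begin{proof}
Fix a countable base of the topology of $K$. Let $x$ be a point at which $Y$ is a.s.\ continuous, Proposition~\ref{prop:upper} holds, and, for some $k$, \eqref{eq:chain} holds for all chains with basic sets $U_i$ and rational $c_i$. This covers q.e.\ point and all tame points. It remains to show that
\begin{equation}\label{eq:goal}
\liminf_{\eps\to0}\eps\log\PP_x(Y^\eps\in G)\geq-J(\gamma),\qquad G=\Big\{\omega:\ \sup_{t\leq T}\rho(\omega_t,\gamma_t)<\delta\Big\},
\end{equation}
whenever $\gamma_0=\Phi(x)$, $J(\gamma)<\infty$ and $T,\delta>0$.

If $\gamma$ is constant on $[0,T]$, the probability tends to $1$. Otherwise write $\gamma=\bar\gamma\circ s$ on $[0,T]$, with $\bar\gamma$ parametrised by arclength. Replacing $s(t)$ by $(1-\beta)s(t)+\beta ts(T)/T$ moves the path by at most $\beta s(T)$ and, by convexity, does not increase $J$. Taking $\beta>0$ small and shrinking $\delta$, we may assume that $\gamma$ is constant on no subinterval of $[0,T]$. Each subinterval then has infinite image. We can therefore choose $0=t_0<\dots<t_n=T$ such that, with $\Delta_i=t_i-t_{i-1}$,
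\[
\ell_i:=d(\gamma_{t_{i-1}},\gamma_{t_i})>0\qquad\text{and}\qquad4\sqrt{J(\gamma)\Delta_i}<\delta .
\]
By \eqref{eq:holder}, every $\omega$ with $J(\omega)\leq J(\gamma)$ which agrees with $\gamma$ at all $t_i$ belongs to $G$. Set
\[
b_i=\frac{\ell_i}{2\Delta_i},\qquad I=\sum_i\frac{\ell_i^2}{4\Delta_i}=\sum_ib_i^2\Delta_i=\frac12\sum_ib_i\ell_i\leq J(\gamma).
\]
For $\theta\in[0,\infty)^n$ write $\bar\theta_i=\theta_1+\dots+\theta_i$. Fix $\eta\in(0,I)$ and define
\[
S(\omega,\theta)=J_{\Phi(x)}(\omega)+\sum_ib_i^2\theta_i,\qquad O=G\times\Big\{\theta:\ \sum_ib_i^2\theta_i>I-\eta\Big\}.
\]
The function $S$ has compact sublevels, and $O$ is open.

Suppose that $\omega_{\bar\theta_i}=\gamma_{t_i}$ for all $i$. Then
\[
S(\omega,\theta)\geq\sum_i\Big(\frac{\ell_i^2}{4\theta_i}+b_i^2\theta_i\Big)\geq\sum_ib_i\ell_i=2I .
\]
Equality throughout forces $\theta_i=\Delta_i$ and $J(\omega)=I$, and hence $(\omega,\theta)\in O$. It follows that there are basic open sets $U_i\ni\gamma_{t_i}$ and $\eta'\in(0,\eta)$ such that
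\begin{equation}\label{eq:gap}
S\geq2I+\eta'\text{ on the closed set }Z\setminus O,\qquad Z:=\{(\omega,\theta):\ \omega_{\bar\theta_i}\in\overline U_i\text{ for all }i\}.
\end{equation}
Otherwise, shrinking the $U_i$ to points and $\eta'$ to $0$, compactness would produce $(\omega,\theta)\notin O$ with $S(\omega,\theta)\leq2I$ and $\omega_{\bar\theta_i}=\gamma_{t_i}$ for all $i$.

Choose rational $c_i\geq b_i$ with $\sum c_i\ell_i<2I+\eta'$. Let $\theta^\eps_1,\dots,\theta^\eps_n$ be independent of each other and of $X$. For $i\geq2$ let $\theta^\eps_i$ be exponential with rate $c_i^2/\eps$, and let $\theta^\eps_1$ be a sum of $k+1$ independent exponentials with rate $c_1^2/\eps$. With $z=1/\eps$, the Markov property gives
\[
\PP\big((Y^\eps,\theta^\eps)\in Z\big)\geq\big(R^k_{c_1z}h^1_z\big)(x).
\]
Since $\Lambda_1(\Phi(x))\leq\sum c_i\ell_i$, we infer from \eqref{eq:chain} that
\begin{equation}\label{eq:Z}
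\liminf_{\eps\to0}\eps\log\PP\big((Y^\eps,\theta^\eps)\in Z\big)>-2I-\eta' .
\end{equation}
The vectors $\theta^\eps$ satisfy the large-deviation upper bound with the good rate function $\sum c_i^2\theta_i\geq\sum b_i^2\theta_i$. By independence and Proposition~\ref{prop:upper}, the pairs $(Y^\eps,\theta^\eps)$ satisfy it with rate function $S$. So by \eqref{eq:gap} the set $Z\setminus O$ is negligible in \eqref{eq:Z}, and \eqref{eq:Z} holds with $O$ in place of $Z$. On the other hand
\[
\PP\big((Y^\eps,\theta^\eps)\in O\big)\leq\PP_x(Y^\eps\in G)\,e^{-(I-\eta-o(1))/\eps}.
\]
Hence the left-hand side of \eqref{eq:goal} is at least $-I-2\eta$. Letting $\eta\to0$ completes the proof.
\end{proof}

\begin{remark}
By Proposition~\ref{prop:model} and the contraction principle, for any sequence $g_j\in\dD_0$ the $\R^\N$-valued process $(g_j(X_{\eps t}))_j$ satisfies a path LDP from q.e.\ starting point. If $E$ is compact and the continuous elements of $\dD_0$ separate points, this is an LDP for $X$ itself. This covers every closable form $\int\langle A\nabla f,\nabla f\rangle\,\rd\mu$ on the smooth functions of a compact manifold, with $A\geq0$ symmetric, bounded and measurable, however degenerate $A$ and $\mu$ may be. At the other extreme, if $\dD_0$ contains only constants, then Theorem~\ref{thm:main} carries no information.
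\end{remark}

\section{Consequences for Metric Measure Spaces}

\subsection{Equivalence of Varadhan's formula and Schilder's theorem}
For a metric $d$ on $E$ we define $J_x$ on $C([0,\infty);E)$ as before.

\begin{theorem}\label{thm:iff}
Let $\mu$ have full support and let $d$ be a metric inducing the topology of $E$. If \eqref{eq:V} holds, then $(X_{\eps t})_{t\geq0}$ satisfies the weak LDP with rate function $J_x$ under $\PP_x$, for q.e.\ $x$. If $(E,d)$ is proper, the following are equivalent:
\begin{enumerate}[(i)]
\item Varadhan's formula \eqref{eq:V} holds for $d$;
\item $d$ is geodesic, and the full LDP with rate function $J_x$ holds for q.e.\ $x$;
\item $d$ is geodesic, and the full LDP with rate function $J_x$ holds for a.e.\ $x$.
\end{enumerate}
Under \eqref{eq:V}, the weak LDP, and in the proper case the full LDP, also holds at every $x$ for which there are $C,N$ with $\PP_x(X_t\in\cdot)\leq Ct^{-N}\mu$ for $0<t\leq1$.
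\end{theorem}

\begin{proof}
Assume \eqref{eq:V} and regard $E$ as a subspace of the model $K$ from Proposition~\ref{prop:embed}. The laws are carried by the subspace $C([0,\infty);E)$ of $\Omega$. It inherits from Theorem~\ref{thm:main} the lower bound for open sets and the upper bound for compact sets. If $E$ is proper, this subspace contains $\{J_x<\infty\}$, so it also inherits the upper bound for closed sets. The points in the last assertion are tame because $\Phi$ is continuous.

To finish (i)$\Rightarrow$(ii), let $U$ be an open ball. By Theorem~\ref{thm:HR}, $4t\log P_t\1_U\to-d(\cdot,U)^2$ a.e.\ along a sequence $t\to0$. Comparing with the upper bound, for a.e.\ $x$ there is a path with $\omega_1\in\overline U$ and $4J_x(\omega)\leq d(x,U)^2$. Let $U$ shrink to a given point and $x$ tend to another. The Arzel\`a--Ascoli theorem then yields a geodesic between the two points.

Clearly (ii) implies (iii). Under (iii), $4t\log\PP_x(X_t\in U)\to-d(x,U)^2$ for a.e.\ $x$ and every nonempty open $U$. Theorem~\ref{thm:HR} then gives $d_U=d(\cdot,U)$ a.e., which is (i).
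\end{proof}

\begin{remark}
The exceptional set cannot be removed. On $[0,1]$ take $\mu=w\,\rd x$ and $\eE(f)=\int|f'|^2w\,\rd x$ with maximal domain, where $w$ is bounded, continuous and positive on $(0,1]$ and $\int_0^1\mu([0,x])/w(x)\,\rd x=\infty$. Then $\dD_0$ consists of the $1$-Lipschitz functions, so \eqref{eq:V} holds. But $0$ is a natural boundary in Feller's classification, and the diffusion cannot leave it.

Nor is it enough to require \eqref{eq:V} for open $B$ only. In the flat three-torus choose countably many disjoint minimising segments whose pairs of endpoints are dense among all pairs of points. On each segment run reflecting Brownian motion with generator $\partial_s^2$. Off their union, which is polar for Brownian motion, run the diffusion with generator $\frac12\Delta$. This process is reversible for a mixture of volume and all the length measures, and it satisfies \eqref{eq:V} for the flat metric and open $B$. Yet from Lebesgue-a.e.\ point its rate function is $2J_x$.
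\end{remark}

\subsection{Infinite measures and non-proper RCD spaces}\label{ssec:RCD}
In this subsection paths run over $[0,1]$, and their laws are restricted to the event that no explosion has occurred.

\begin{corollary}\label{cor:infinite}
Let $(E,d)$ be complete and separable, let $m$ be a Borel measure of full support which is finite on balls, and let $(\eE,\fF)$ be a symmetric, quasi-regular, strongly local Dirichlet form on $L^2(m)$. Assume that a bounded function with bounded support lies in $\fF$ and satisfies $\Gamma(f)\leq m$ if and only if it has a $1$-Lipschitz version. Then for q.e.\ $x$ the paths $(X_{\eps t})_{t\in[0,1]}$ satisfy the weak LDP with rate function $J_x$, and the full LDP if $E$ is proper. Moreover, for q.e.\ $x$,
\begin{equation}\label{eq:onetime}
\limsup_{t\to0}4t\log\PP_x(X_t\in C)\leq-d(x,C)^2\qquad\text{for all compact }C\subset E.
\end{equation}
\end{corollary}

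\begin{proof}
Fix $o\in E$ and $R\in\N$. Let $w$ be a continuous, positive, nonincreasing function of $d(o,\cdot)$ with $w=1$ on $B(o,R)$ and $\int w\,\rd m<\infty$. Put $\chi_k=(k-d(o,\cdot))^+\wedge1$ and
\[
\eE'(f)=\int w\,\rd\Gamma(f),\qquad\fF'=\{f\in L^2(wm):\ \chi_kf\in\fF\text{ for all }k,\ \eE'(f)<\infty\}.
\]
Since $w$ is bounded below on balls, the Leibniz rule shows that multiplication by $\chi_k$ is bounded from $\fF'$ to $\fF$, and that $\chi_kf\to f$ in either space. Hence $\eE'$ is a strongly local Dirichlet form with energy measure $w\Gamma$, and $\fF$ embeds densely in $\fF'$. The two forms have the same nests, so $\eE'$ is quasi-regular with the same exceptional sets. Also $1\in\fF'$. Replacing a bounded $f\geq0$ by $f\wedge(k-d(o,\cdot))^+$ and letting $k\to\infty$, we see that the class $\dD_0$ of $\eE'$ consists of the bounded $1$-Lipschitz functions. After dividing form and measure by $\int w\,\rd m$, condition \eqref{eq:V} therefore holds.

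Theorem~\ref{thm:iff} gives the asserted LDPs for the diffusion $X'$ of $\eE'$. Use the model of Proposition~\ref{prop:embed} with $x_1=o$, and let $\hat f$ be the continuous extension of $d(o,\cdot)\wedge R$. The sets $\{\omega_1\in C\}$ and $\{\max_{t\leq1}\hat f(\omega_t)=R\}$ are closed in $\Omega$. So Theorem~\ref{thm:main} gives \eqref{eq:onetime} for $X'$, and for q.e.\ $x\in B(o,R)$
\[
\limsup_{\eps\to0}4\eps\log\PP_x\big(X'\text{ leaves }B(o,R)\text{ by time }\eps\big)\leq-(R-d(o,x))^2.
\]
The parts of $\eE$ and $\eE'$ on $B(o,R)$ coincide, and so do the killed processes for q.e.\ starting point \cite[Section 4.4]{FOT}. Thus the probabilities of any set of paths on $[0,\eps]$ for $X$ and for $X'$ differ by at most this exit probability. Letting $R\to\infty$ proves all claims.
\end{proof}

The next statement answers the question in \cite[Introduction]{GTT}.

\begin{corollary}
Let $(E,d,m)$ be any $\RCD(\kappa,\infty)$ space with $m$ of full support, and let $p_t$ be its heat kernel. For every $x\in E$, the measures $p_t(x,\cdot)m$ satisfy the weak LDP with speed $1/t$ and rate function $d(x,\cdot)^2/4$. For q.e.\ $x$, Brownian motion satisfies the weak LDP on path space with rate function $J_x$.
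\end{corollary}

\begin{proof}
The space is a length space, and the form $\int|\nabla f|^2\,\rd m$ satisfies the hypotheses of Corollary~\ref{cor:infinite}; see \cite{AGS,Sav}. This gives the second claim. Together with \eqref{eq:onetime} it gives the first claim for a.e.\ starting point $y$, hence on a dense set. The dimension-free Harnack inequality \cite{Li} implies, for $p>1$, Borel sets $A$, $t\leq1$ and all $x,y$, that
\[
(P_t\1_A(x))^p\leq P_t\1_A(y)\,\exp\big(C_{p,\kappa}\,d(x,y)^2/t\big).
\]
Use this for compact $A$, and with $x,y$ exchanged for open $A$. Letting first $t\to0$, then $y\to x$ within the dense set, and finally $p\to1$, gives both bounds at $x$.
\end{proof}

\subsection{Sticky-reflecting Brownian motion in general domains}
We finally turn to the process studied in \cite{BMRR,CMN}. Let $D\subset\R^n$, $n\geq2$, be a bounded connected open set with smooth boundary, and let $a>0$. On $E=\overline D$ let $\mu$ be $c$ times the sum of volume and surface measure, with $c$ a normalising constant, and let
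\[
\eE(f)=c\int_D|\nabla f|^2+ca\int_{\partial D}|\nabla^\tau f|^2,\qquad\fF=\{f\in H^1(D):\ f|_{\partial D}\in H^1(\partial D)\},
\]
where $\nabla^\tau$ is the tangential gradient. We take for $X$ the associated Feller diffusion; see \cite{GV} and \cite[Section 2]{CMN}. The measure $\mu$ is not doubling, so the Harnack-type theory does not apply. Set $\nu=1$ in $D$ and $\nu=\nu_0:=\max(a,1)^{-1/2}$ on $\partial D$.

\begin{corollary}
For every $a>0$ and every $x\in\overline D$, the paths $(X_{\eps t})_{t\in[0,1]}$ satisfy the LDP on $C([0,1];\overline D)$ with the good rate function
\[
\frac14\int_0^1\nu(\omega_t)^2\,|\omega'_t|^2\,\rd t\quad\text{if }\omega\in H^1\text{ and }\omega_0=x,\qquad+\infty\quad\text{otherwise}.
\]
\end{corollary}

\begin{proof}
Let $d(x,y)$ be the infimum of $\int\nu(\omega)|\omega'|$ over Lipschitz paths in $\overline D$ from $x$ to $y$. This metric is bi-Lipschitz equivalent to the Euclidean one, and locally equal to it in $D$. On the boundary, $\nu_0|x-y|\leq d(x,y)\leq\nu_0d_{\partial D}(x,y)$, and $d_{\partial D}(x,y)/|x-y|\to1$ as $y\to x$. Almost every time spent on $\partial D$ is an accumulation point of such times. Hence the $d$-speed of an absolutely continuous path is $\nu(\omega)|\omega'|$ a.e.

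The class $\dD_0$ is given by the conditions $|\nabla f|\leq1$ and $|\nabla^\tau f|\leq a^{-1/2}$. The first makes $f$ Lipschitz on $\overline D$ with $|\nabla^\tau f|\leq1$, as noted in \cite{BMRR}, so the second may be replaced by $|\nabla^\tau f|\leq\nu_0$. The preceding argument then gives $|(f\circ\omega)'|\leq\nu(\omega)|\omega'|$ a.e., so $f$ is $1$-Lipschitz for $d$. Conversely, every $1$-Lipschitz function for $d$ satisfies both conditions. Thus \eqref{eq:V} holds.

The Sobolev and trace embeddings give $\|f\|_{L^q(\mu)}^2\leq C\eE_1(f)$ for some $q>2$. Hence $\|P_t\|_{L^1\to L^\infty}\leq Ct^{-N}$ for $t\leq1$, by \cite[Section 2.4]{Dav}. By the Feller property, $\PP_x(X_t\in\cdot)\leq Ct^{-N}\mu$ for every $x$. Theorem~\ref{thm:iff} now applies at every starting point.
\end{proof}

\end{document}
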